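# Crepant categorical resolutions of Gorenstein rational singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a complex algebraic variety with Gorenstein rational singularities. We construct an orbifold resolution $\widetilde Y\to Y$ and a semiorthogonal decomposition of $\mathcal D^b(\widetilde Y)$ in which one component is a crepant categorical resolution of $\mathcal D^b(Y)$, and the others are derived categories of smooth stacks lying over the singular locus. The crepant component is also admissible in the derived category of a smooth variety projective over $Y$, and this property characterizes Gorenstein rational singularities. For quasiprojective threefolds an ordinary resolution suffices.

## 1. Introduction

A crepant resolution of a singularity is a smooth minimal model of it, and most singularities have none. Kuznetsov [K] proposed to look for a substitute inside the derived category of a non-crepant resolution.

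Call a triangulated category *regular* if it is equivalent to an admissible subcategory of the bounded derived category of a smooth variety. A *categorical resolution* of $\mathcal D^b(Y)$ consists of a regular category $\widetilde{\mathcal D}$ and functors
$$\pi_*:\widetilde{\mathcal D}\to\mathcal D^b(Y),\qquad \pi^*:\mathcal D^{\rm perf}(Y)\to\widetilde{\mathcal D},$$
with $\pi^*$ left adjoint to $\pi_*$ and $\mathrm{id}\cong\pi_*\pi^*$. It is *crepant* if $\pi^*$ is also right adjoint to $\pi_*$. Later papers say *weakly crepant*; we keep the original term.

Theorem 1 of [K] produces a crepant categorical resolution inside $\mathcal D^b(\widetilde Y)$ under two hypotheses on a resolution $\widetilde Y\to Y$. The exceptional locus must be an irreducible divisor, and this divisor must have a rectangular Lefschetz decomposition whose length is the discrepancy plus one.

Abuaf [A1] replaced these hypotheses by the existence of a *wonderful* resolution, a tower of blowups subject to strong transversality conditions. This covers Gorenstein determinantal varieties. He also raised the question whether the conclusion holds for all Gorenstein rational singularities. Other known cases include quotient singularities, where one uses the quotient stack [A2], nodes [KS] and cusps [F]. Kuznetsov and Lunts [KL] constructed categorical resolutions of arbitrary singularities, but these need not be crepant. Minimal categorical resolutions need not exist [HS].

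Our aim is to remove the hypotheses on the resolution altogether, by allowing it to be an orbifold.

**Theorem 1.** *Let $Y$ be a complex variety with Gorenstein rational singularities. There are an orbifold $\widetilde Y$, a proper birational morphism $\pi:\widetilde Y\to Y$ which is an isomorphism over the smooth locus, and a $Y$-linear semiorthogonal decomposition*
$$\mathcal D^b(\widetilde Y)=\big\langle \mathcal A_{1,m_1-1},\dots,\mathcal A_{1,1},\ \dots,\ \mathcal A_{r,m_r-1},\dots,\mathcal A_{r,1},\ \widetilde{\mathcal D}\big\rangle \tag{1}$$
*such that $(\widetilde{\mathcal D},\pi_*,\pi^*)$ is a crepant categorical resolution of $\mathcal D^b(Y)$. Here $\mathcal A_{j,k}\cong\mathcal D^b(Z_j)$, where $Z_j$ is a smooth stack proper over the singular locus of $Y$. One can take $\widetilde Y$ to be a root stack over an ordinary resolution of $Y$, along a simple normal crossing divisor.*

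Stacks can be avoided at the price of raising the dimension. In this form the statement has a converse, so the assumption on $Y$ is optimal.

**Theorem 2.** *A complex variety $Y$ has Gorenstein rational singularities if and only if there are a smooth variety $P$, a projective morphism $f:P\to Y$, and an admissible subcategory of $\mathcal D^b(P)$ containing $f^*\mathcal D^{\rm perf}(Y)$ which, with the functors $f_*$ and $f^*$, is a crepant categorical resolution of $\mathcal D^b(Y)$.*

The strictest form of the question, which is the one in [A1], asks for a smooth variety birational to $Y$. We answer it in dimension three. We have not been able to decide it in higher dimensions.

**Theorem 3.** *Every quasiprojective complex threefold $Y$ with Gorenstein rational singularities has a resolution $\widetilde Y\to Y$ by a smooth variety such that a $Y$-linear admissible subcategory of $\mathcal D^b(\widetilde Y)$ is a crepant categorical resolution of $\mathcal D^b(Y)$.*

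The categorical part of the proof of Theorem 1 follows [K] and [A1]. It needs a tower of weighted blowups with smooth centres, all of whose stages have Gorenstein rational singularities. Hironaka's algorithm does not preserve this class. We build the tower from Li's normalized volume [Li] and the stable degeneration theorem. The volume alone neither defines smooth centres nor improves at each step, so we refine it by an invariant modelled on that of Abramovich–Temkin–Włodarczyk [ATW] and McQuillan [M].

Section 2 collects background. Section 3 derives (1) from a suitable tower. Sections 4 and 5 study the local invariant, and Section 6 constructs the tower. Section 7 establishes regularity, which completes the proofs of Theorems 1 and 2. Threefolds are treated in Section 8.

## 2. Preliminaries

### 2.1. Notation

We work over $\mathbb C$. A *stack* is a separated Deligne–Mumford stack of finite type. An *orbifold* is a smooth irreducible stack with trivial generic stabilizer. Points are closed points, local statements about stacks refer to étale charts, and functors are derived. A subcategory is *$Y$-linear* if it is stable under tensor products with pullbacks of perfect complexes on $Y$.

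We use Grothendieck duality for stacks [N]. Let $f:Y'\to Y$ be a proper birational morphism of stacks with Gorenstein rational singularities, and put $\omega_f=\omega_{Y'}\otimes f^*\omega_Y^{-1}$. Then $f_*\mathcal O=f_*\omega_f=\mathcal O$. Hence on perfect complexes $f^!=f^*(-)\otimes\omega_f$ is fully faithful and $f_*f^!\cong\mathrm{id}$.

We also use Elkik's theorem [E]. If a fibre of a flat morphism has a Gorenstein rational singularity at a point, so do the fibres at all nearby points, and so does the total space when the base is smooth.

### 2.2. A criterion of crepancy

**Lemma 2.1** (cf. [K, Section 4]). *Let $\pi:\widetilde Y\to Y$ be a proper birational morphism from an orbifold to a variety with Gorenstein rational singularities. Let $\mathcal A\subset\mathcal D^b(\widetilde Y)$ be a $Y$-linear admissible subcategory with $\pi_*\mathcal A=0$, containing the cone of $\mathcal O\to\omega_\pi$. Then $\widetilde{\mathcal D}={}^\perp\mathcal A$ is $Y$-linear, admissible, and contains $\pi^*\mathcal D^{\rm perf}(Y)$. Moreover $\pi^*$ is both left and right adjoint to $\pi_*|_{\widetilde{\mathcal D}}$.*

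*Proof.* Linearity is clear. By relative Serre duality ${}^\perp\mathcal A=\mathcal A^\perp\otimes\omega_\pi^{-1}$, so this category is admissible on both sides. For perfect $G$ we have $\mathrm{Hom}(\pi^*G,\mathcal A)=0$, and the cone of $\pi^*G\to\pi^!G$ lies in $\mathcal A$. Therefore, for $F\in\widetilde{\mathcal D}$,
$$\mathrm{Hom}(F,\pi^*G)\cong\mathrm{Hom}(F,\pi^!G)\cong\mathrm{Hom}(\pi_*F,G).\qquad\square$$

### 2.3. Weightings

Here local rings are complete and Noetherian, with residue field $\mathbb C$. A *weighting* $u$ of a local ring is a finite system of generators of its maximal ideal, with real weights $\ge0$. It defines the filtration by the ideals $\mathcal F^\lambda$ generated by monomials of weight $\ge\lambda$. We write $u(c)=\sup\{\lambda: c\in\mathcal F^\lambda\}$.

A *family* $(R,x)$ over a local ring $\Lambda$ is a flat local $\Lambda$-algebra $R$ with elements $x_j$, of weights $\xi_j>0$, that generate the maximal ideal of $R_0=R/\mathfrak m_\Lambda R$. Write $|a|=\sum a_j\xi_j$ and
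$$B=\operatorname{gr}R_0=\mathbb C[X]/(f_1,\dots,f_l),$$
with $f_k$ homogeneous of degree $\delta_k$. *Equations* of the family are series $F_k=\sum_a c_{ka}X^a\in\Lambda[[X]]$ with $F_k(x)=0$, whose reductions modulo $\mathfrak m_\Lambda$ are $f_k$ plus terms of higher weight.

A weighting $u$ of $\Lambda$ gives a weighting $(x,u)$ of $R$. We call it *flat* if the equations can be chosen so that
$$u(c_{ka})+|a|\ge\delta_k\quad\text{for all }k,a.\tag{2}$$

**Lemma 2.2.**

1. *The weighting $(x,u)$ is flat if and only if the surjection $\operatorname{gr}R\otimes_{\operatorname{gr}\Lambda}\mathbb C\to B$ is bijective.*
2. *If (2) holds, then $\operatorname{gr}R=(\operatorname{gr}\Lambda)[X]/(\bar F_1,\dots,\bar F_l)$, where $\bar F_k$ is the class of degree $\delta_k$. Any monomial basis of $B$ is a basis of $\operatorname{gr}R$ over $\operatorname{gr}\Lambda$.*
3. *Statement 2 remains true when $\xi,\delta$ are replaced by other positive weights for which $f_k$ is still the initial form of the reduction of $F_k$.*
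4. *If $(x,u)$ is flat and the classes of some elements $x'_j\in\mathcal F^{\xi'_j}$, with $\xi'_j>0$, generate $B$, then $(x',u)$ is flat and defines the same filtration.*

*Proof.* If (2) holds, the $f_k$ vanish in $\operatorname{gr}R\otimes\mathbb C$. Conversely, writing out their vanishing there gives equations satisfying (2). This proves statement 1.

Let $\{\beta\}$ be a monomial basis of $B$. It is a topological basis of $R_0$. By flatness, each element of $R$ has a unique expansion $\sum c_\beta\beta(x)$ with $c_\beta\in\Lambda$. This fact does not involve the weights.

In the situation of statement 2 or 3, the $\beta$ span $(\operatorname{gr}\Lambda)[X]/(\bar F)$ by Nakayama's lemma, so they span its quotient $\operatorname{gr}R$. By successive approximation, $\mathcal F^\lambda$ consists of the expansions with $u(c_\beta)+|\beta|\ge\lambda$ for all $\beta$. Uniqueness of expansions shows that the $\beta$ are independent in $\operatorname{gr}R$. Both statements follow.

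In statement 4, the classes of the $x'_j$ generate $\operatorname{gr}R$ over $\operatorname{gr}\Lambda$ by Nakayama's lemma. So the filtrations agree, and statement 1 applies. $\square$

Let $\Gamma\subset\mathbb R$ be a finitely generated subgroup containing all weights under consideration. A *rounding* is a homomorphism $\phi:\Gamma\to\mathbb Z$ such that $\phi/\nu$ is sufficiently close to the inclusion for some $\nu>0$. Monomial ideals are finitely generated. So we may require, for finitely many prescribed $\lambda\in\Gamma$ including $0$ and the $\delta_k$, that monomials of weight $>\lambda$ have rounded weight $>\phi(\lambda)$. Then rounding preserves (2), and by Lemma 2.2(3) it preserves the algebra $\operatorname{gr}R$.

### 2.4. Normalized volumes

Let $y$ be a klt point of an $n$-dimensional variety; Gorenstein rational points are klt. For a real valuation $v$ centred at $y$, let $A(v)$ be its log discrepancy, which is lower semicontinuous in $v$ [BFFU]. Let $\mathfrak a_\lambda(v)$ be its valuation ideals, and put
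$$\operatorname{vol}(v)=\lim_{\lambda\to\infty}\frac{n!}{\lambda^n}\dim\mathcal O/\mathfrak a_\lambda(v),\qquad \theta(y)=n^{-n}\inf_v A(v)^n\operatorname{vol}(v).$$
The product $A(v)^n\operatorname{vol}(v)$ is the *normalized volume*; it is taken to be infinite when $A(v)$ is.

**Theorem 2.3** (stable degeneration; [Bl, LX, X, XZ1, XZ2], see also [XZ3, Section 2]). *The infimum is attained by a unique valuation $v_y$ with $A(v_y)=n$, and $v_y$ is quasi-monomial. The algebra $G_y=\operatorname{gr}_{v_y}\mathcal O_y$ is finitely generated, with klt spectrum. Its degree valuation minimizes the normalized volume at the vertex, and has the same normalized volume as $v_y$.*

In particular $\theta(y)=\operatorname{vol}(v_y)$.

**Theorem 2.4.**

1. ([BL, X]) *In a flat family of pointed Gorenstein rational singularities over a normal base, $\theta$ is constructible and lower semicontinuous.*
2. ([LiuX, Appendix A]) *We have $0<\theta\le1$, and $\theta=1$ exactly at smooth points.*
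3. ([XZ3, Theorem 1.2]) *In a fixed dimension, the values of $\theta$ have no positive accumulation point.*

**Theorem 2.5** (a special case of [ChZ, Theorem 1.1]). *Let $Y$ be klt and let $\gamma:S\to Y$ be a morphism from a smooth curve along which $\theta$ is constant. There is a multiplicative filtration of $\mathcal O_{Y\times S}$ by ideals $\mathfrak b_\lambda$, cosupported on the graph of $\gamma$, such that $\mathcal O/\mathfrak b_\lambda$ is flat over $S$ and $\mathfrak b_\lambda$ restricts to $\mathfrak a_\lambda(v_{\gamma(s)})$ on each fibre.*

A *cone* will mean a finitely generated algebra $G=\bigoplus_{\lambda\in\mathbb R_{\ge0}}G_\lambda$ with $G_0=\mathbb C$ and with Gorenstein rational singularities. Let $A(G)$ be the degree of the generator of $\omega_G$. It is the log discrepancy of the degree valuation [LX], so it is positive if $\dim G>0$. Let $\operatorname{vol}(G)$ be the volume of that valuation. Both numbers depend only on the Hilbert function of $G$; for $A(G)$ this follows from the Gorenstein symmetry of the Hilbert series.

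We call $G$ *semistable* if $A(G)=\dim G$ and the degree valuation minimizes the normalized volume.

## 3. Kollár blowups and categorical resolutions

Let $Y$ be an irreducible stack with Gorenstein rational singularities.

**Definition 3.1.** A *Kollár centre* on $Y$ is a multiplicative filtration $(\mathfrak a_k)_{k\in\mathbb Z}$ by coherent ideals, with $\mathfrak a_k=\mathcal O_Y$ for $k\le0$ and with finitely generated Rees algebra, such that:

- $Z=V(\mathfrak a_1)$ is smooth, connected and different from $Y$;
- $C=\operatorname{Spec}\bigoplus\mathfrak a_k/\mathfrak a_{k+1}$ is flat over $Z$, and its fibres are spectra of cones.

Put $\mathcal Y=\operatorname{Spec}\bigoplus_{k\in\mathbb Z}\mathfrak a_ks^{-k}$. Then $C=\{s=0\}$ and $\mathcal Y\setminus C=Y\times\mathbb G_m$. Let $V=Z\times\mathbb A^1\subset\mathcal Y$ be the zero locus of the elements of positive degree. The *Kollár blowup* is the stack-theoretic Proj of the Rees algebra,
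$$\sigma:Y'=[(\mathcal Y\setminus V)/\mathbb G_m]\to Y.$$
It is proper and is an isomorphism away from $Z$. Let $i:E\to Y'$ be the Cartier divisor $s=0$, and let $p:E\to Z$ be the projection, which is flat. When $Z$ is a point, $E$ is a Kollár component.

**Lemma 3.2.** *The stacks $\mathcal Y$ and $Y'$ have Gorenstein rational singularities. The number $m=A(G)\ge1$ is the same for all fibres $\operatorname{Spec}G$ of $C\to Z$, and*
$$\omega_\sigma=\mathcal O((m-1)E),\qquad p_*\mathcal O_E=\mathcal O_Z,\qquad p_*\mathcal O_E(kE)=0\quad(1\le k\le m-1).$$

*Proof.* The first claim follows from Elkik's theorem, applied to $C\to Z$ and then to $\mathcal Y\to\mathbb A^1$.

Let $\eta$ be a local generator of $\omega_Y$. Since $\mathcal Y$ is normal and $C$ is a prime principal divisor, $s^{-m}\eta\wedge ds$ generates $\omega_{\mathcal Y}$ for some integer $m$. By adjunction, the canonical module of each fibre $G$ is generated in degree $m$. Dividing by the invariant form $ds/s$ shows that $\eta$ vanishes to order $m-1$ along $E$.

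By local duality, the local cohomology of $G$ at the vertex lives in degrees $\le-m$. So for $j>-m$ the cohomology of $\mathcal O(j)$ on the fibre of $p$ is $G_j$, placed in degree zero. It remains to use $\mathcal O_E(E)=\mathcal O(-1)$ and base change. $\square$

Now let $Y$ be a variety, and suppose we have a tower of Kollár blowups
$$\widetilde Y=Y_r\to\dots\to Y_1\to Y_0=Y\tag{3}$$
with $\widetilde Y$ smooth. Give the data of the $j$-th blowup the index $j$, and let $\rho_j:\widetilde Y\to Y_j$ be the projection. For $1\le k\le m_j-1$, let $\mathcal A_{j,k}$ be the essential image of
$$\Psi_{j,k}:\mathcal D^b(Z_j)\to\mathcal D^b(\widetilde Y),\qquad F\mapsto\rho_j^!\,i_{j*}\big(p_j^*F\otimes\mathcal O(kE_j)\big).$$
This makes sense because $Z_j$ is smooth and $E_j$ is Cartier, so that $\rho_j^!$ is applied to a perfect complex.

**Proposition 3.3.** *The functors $\Psi_{j,k}$ are fully faithful and give a $Y$-linear semiorthogonal decomposition (1). The category $\widetilde{\mathcal D}$ has all the properties listed in Lemma 2.1.*

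*Proof.* Fix $j$ and drop it from the notation. Let $1\le k\le l\le m-1$. The triangle $i^*i_*H\to H\to H(-E)[2]$ shows that $\mathrm{RHom}(\Psi_kF,\Psi_lF')$ is an extension of the two complexes
$$\mathrm{RHom}\big(F,F'\otimes p_*\mathcal O_E((l-k)E)\big),\qquad \mathrm{RHom}\big(F,F'\otimes p_*\mathcal O_E((l-k+1)E)\big)[-1].$$
By Lemma 3.2 the second is zero. The first is $\mathrm{RHom}(F,F')$ if $k=l$, and is zero if $k<l$.

The same lemma gives $\rho_{j-1\,*}\mathcal A_{j,k}=0$. Hence $\pi_*\mathcal A_{j,k}=0$. By adjunction we also get $\mathrm{Hom}(\mathcal A_{j,k},\mathcal A_{j',l})=0$ for $j'<j$.

Each $\Psi_{j,k}$ is $Y$-linear. Its kernel is a perfect complex on $Z_j\times\widetilde Y$ with support proper over both factors, so it has both adjoints. Thus the $\mathcal A_{j,k}$ generate a $Y$-linear admissible subcategory $\mathcal A$.

Finally, $\mathcal O\to\omega_\pi$ is the composition of the morphisms
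$$\rho_j^!\mathcal O\to\rho_j^!\mathcal O(E_j)\to\dots\to\rho_j^!\mathcal O((m_j-1)E_j)=\rho_{j-1}^!\mathcal O,\qquad j=r,\dots,1.$$
Their cones are the objects $\Psi_{j,k}(\mathcal O)\in\mathcal A$. So Lemma 2.1 applies. $\square$

The next three sections are devoted to the geometric input.

**Proposition 3.4.** *Every variety with Gorenstein rational singularities has a tower (3) with $\widetilde Y$ smooth and with all centres lying over the singular locus.*

## 4. Cones

In this section and the next, $Y$ is an $n$-dimensional variety with Gorenstein rational singularities.

**Lemma 4.1.** *For every $y\in Y$ the algebra $G_y$ is a semistable cone. Conversely, suppose a weighting of $\widehat{\mathcal O}_{Y,y}$ with positive weights has a cone $G$ as its graded algebra. Assume that either $G$ is semistable, or $A(G)=n$ and $\operatorname{vol}(G)\le\theta(y)$. Then the weighting defines $v_y$, and $\theta(y)=\operatorname{vol}(G)$.*

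*Proof.* Lifts of homogeneous generators of $G_y$ form a weighting that defines $v_y$. Round it and form $\mathcal Y$ as in Section 3. The divisor $C=\operatorname{Spec}G_y$ is klt, so $\mathcal Y$ is normal and Cohen–Macaulay. The argument of Lemma 3.2 shows that $\omega_{\mathcal Y}$ is invertible. Hence $G_y$ is Gorenstein, and the first claim follows from Theorem 2.3.

For the converse, the weighting defines a valuation $v$, since $G$ is a domain. A rounding $\phi$ turns the weighting into a Kollár centre. By Lemma 3.2 the corresponding valuation $v_\phi$ has log discrepancy $\phi(A(G))$. As $\phi/\nu$ tends to the inclusion, $v_\phi/\nu$ tends to $v$. Therefore $A(v)\le A(G)=n$.

If $G$ is semistable, Theorem 2.4(1) for $\mathcal Y\to\mathbb A^1$ gives $\operatorname{vol}(G)\le\theta(y)$. So in both cases
$$n^n\theta(y)\le A(v)^n\operatorname{vol}(v)\le n^n\operatorname{vol}(G)\le n^n\theta(y),$$
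and $v=v_y$ by uniqueness. $\square$

In particular, $v_y$ and $\theta(y)$ depend only on the complete local ring.

**Lemma 4.2.** *Let $B$ be a cone. The cone $B[w]$ is semistable if and only if $B$ is semistable and $\deg w=1$.*

*Proof.* We may assume $c=\dim B>0$. By uniqueness, the minimizer on $\operatorname{Spec}B\times\mathbb A^1$ is invariant under scaling of $w$. So it has the form $\sum b_iw^i\mapsto\min_i(v(b_i)+i\tau)$, with $v$ quasi-monomial. The normalized volume of such a valuation is $(A(v)+\tau)^{c+1}\operatorname{vol}(v)/\tau$. It is minimal exactly when $\tau=A(v)/c$ and $v$ is a minimizer. $\square$

A *negative derivation* of a graded algebra is a homogeneous derivation of negative degree. We call the algebra *rigid* if it has no nonzero negative derivations. The first claim of the next lemma is the Lichnerowicz bound of [GMSY].

**Lemma 4.3.** *Let $G$ be a semistable cone. Then $G_\lambda=0$ for $0<\lambda<1$, and $G=B[w_1,\dots,w_d]$ with $B$ a rigid cone and $\deg w_i=1$. In any such presentation, the negative derivations of $G$ are the linear combinations of the $\partial/\partial w_i$. In particular, $d$ and the subalgebra $B$ are uniquely determined.*

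*Proof.* A negative derivation $D$ is locally nilpotent. If it preserves the ideal of the vertex, then $\exp D$ preserves the degree valuation, by uniqueness of the minimizer. This forces $D=0$.

Apply this to the derivation $b\,\partial/\partial s$ of the semistable cone $G[s]$, where $b\in G_\lambda$ and $0<\lambda<1$. We get $b=0$.

If $D\ne0$ is a negative derivation of $G$, it follows that $Dw=1$ for some homogeneous $w$. Then $G=(\ker D)[w]$ by the slice theorem for locally nilpotent derivations. By Lemma 4.2, $\deg w=1$ and $\ker D$ is semistable. Induction gives the presentation.

Finally, a negative derivation sends each $w_i$ to a constant, by the first claim. If it kills all $w_i$, its coefficients with respect to $w$ are negative derivations of $B$, so it is zero. $\square$

For $G=G_y$ we denote these data by $B_y$ and $d(y)$.

## 5. The invariant

### 5.1. Admissible weightings

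Let $R=\widehat{\mathcal O}_{Y,y}$. Choose $x_j\in\mathfrak a_{\xi_j}(v_y)R$, with $\xi_j\ge1$, whose classes generate $B_y$. Choose $w_1,\dots,w_d\in R$ whose classes in degree one generate $G_y$ freely over $B_y$.

The weighting $(x,w;\xi,1)$ defines $v_y$. The classes of the $w_i$ form a regular sequence, so $(R,x)$ is a family over $\mathbb C[[w]]$ with $B=B_y$.

**Definition 5.1.** An *admissible weighting* at $y$ is a flat weighting $(x,w;\xi,t)$, where $x,w$ are chosen as above and $1>t_1\ge\dots\ge t_d\ge0$.

Since all $t_i<1$, flatness is equivalent to the following condition.

$(*)$ There are relations $F_k(X,W)$ between $x,w$ which have $(\xi,t)$-weight $\ge\delta_k$, and whose $(\xi,1)$-initial forms are the $f_k(X)$.

This holds when all $t_i$ are close to $1$. We will see that a lexicographically smallest sequence $t$ exists. Extend it by infinitely many zeros, call the result $t(y)$, and put
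$$\operatorname{inv}(y)=\big(\theta(y),\ n-d(y),\ t(y)\big).$$
We order the invariants lexicographically, so that worse singularities have smaller invariants.

### 5.2. Marked functions

The next lemma is a version of the construction in [ATW], with real marks. Let $M$ be a smooth variety of dimension $d$ and let $y\in M$. Let $\mathcal C$ be a finite set of pairs $(c,\mu)$, where $c$ is a function vanishing at $y$ and $\mu>0$.

A weighting of $\widehat{\mathcal O}_{M,z}$ by regular parameters, with weights in nonincreasing order, is *$\mathcal C$-admissible* if each $c$ has weight $\ge\mu$. It is *optimal* if its weights are lexicographically smallest among the $\mathcal C$-admissible weightings at $z$.

**Lemma 5.2.** *After shrinking $M$, there are coordinates $w$ centred at $y$ and weights $t$ with the following properties. Put $Z=\{w_i=0\text{ whenever }t_i>0\}$.*

1. *Every $\mathcal C$-admissible weighting at a point $z\in M$ has weights $t'\ge t$. One with $t'=t$ exists if and only if $z\in Z$, and then its filtration is that of $(w-w(z);t)$.*
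2. *Each nonzero $t_i$ equals $(\mu-\sum_{j<i}a_jt_j)/b$ for some mark $\mu$ and integers $a_j\ge0$, $b\ge1$.*
3. *For the pullback of $\mathcal C$ to $M\times\mathbb A^1$, the weighting $(w,s;t,0)$ is optimal.*
4. *An optimal weighting at $y$ stays optimal if each $c$ is changed by a series of weight $>\mu$.*

*Proof.* We use induction on $d$. If all $c$ are zero, take $t=0$. Otherwise let $t_1=\max\mu/\operatorname{ord}_yc$, attained by a function $c_0$ of order $b$. Choose a partial derivative $w_1$ of $c_0$, of order $b-1$, with $dw_1(y)\neq0$. Shrink $M$ so that $w_1$ is part of a system of étale coordinates. Then $c_0$ has order $\le b$ everywhere. Hence every $\mathcal C$-admissible weighting, at any point $z$, has $t'_1\ge t_1$.

Suppose $t'_1=t_1$. A derivation lowers weights by at most $t_1$, so $w_1$ has weight $\ge t_1$. Thus $z$ lies on $M_1=\{w_1=0\}$, and $w_1$ may be taken as the first parameter. Changing the other parameters by multiples of $w_1$ does not change the filtration. So the filtration is determined by its restriction to $M_1$. By Taylor expansion in $w_1$, it is $\mathcal C$-admissible exactly when the restriction is admissible for
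$$\mathcal C_1=\{(\partial_{w_1}^jc|_{M_1},\ \mu-jt_1): (c,\mu)\in\mathcal C,\ jt_1<\mu\}.$$
These functions have order $\ge(\mu-jt_1)/t_1$ at $y$. Therefore the inductive hypothesis applies and yields $t_2\le t_1$. This proves statements 1–3.

At $y$ the same argument works for formal functions. It shows that an admissible weighting with weights $t'\neq0$ is optimal exactly when some $c_0$ has order $\mu_0/t'_1$ and the restriction to $M_1$ is optimal. Terms of weight $>\mu_0$ have degree $>\mu_0/t'_1$, so the change in statement 4 preserves the first condition. It changes $w_1$ by terms of weight $>t'_1$, which we undo by an automorphism acting trivially on the graded ring. Then the members of $\mathcal C_1$ change by terms of weight greater than their marks. Statement 4 follows by induction. $\square$

### 5.3. Normal forms

We now reduce admissible weightings to $\mathcal C$-admissible ones, by a kind of Tschirnhaus transformation.

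Consider a family $(R,x)$ over a power series ring $\Lambda$, with equations $F_k$. Grade $\bigoplus_k\mathbb C[X]_{<\delta_k}$ by giving a monomial $X^a$ in the $k$-th summand the *depth* $\delta_k-|a|$. We say that $(x,F)$ is in *normal form* if this space has a graded subspace $\Sigma$ such that
$$\Big(\sum_{|a|<\delta_k}c_{ka}X^a\Big)_k\in\Sigma\otimes\Lambda$$
and the following map is injective:
$$\Sigma\oplus\bigoplus_jB_{<\xi_j}\to\bigoplus_kB_{<\delta_k},\qquad(g,h)\mapsto\Big(g_k+\sum_jh_j\,\partial f_k/\partial X_j\Big)_k.\tag{4}$$
Injectivity on the second summand means that $B$ is rigid. We put
$$\mathcal C=\{(c_{ka},\ \delta_k-|a|):|a|<\delta_k\}.$$

**Lemma 5.3.** *Let $(x,F)$ be in normal form. Let $x'_j\in R$ be such that $x'_j-x_j$ has weight $>\xi_j$ in $R_0$, and give $x'_j$ the weight $\xi_j$. Let $u$ be a weighting of $\Lambda$ by regular parameters such that $(x',u)$ is flat. Then $u$ is $\mathcal C$-admissible, and $(x,u)$ and $(x',u)$ define the same filtration.*

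*Proof.* Expand $x_j=x'_j+\sum_\beta b_{j\beta}\beta(x')$ in a monomial basis of $B$. Then $b_{j\beta}\in\mathfrak m_\Lambda$ for $|\beta|\le\xi_j$. Consider the finitely many inequalities
$$\kappa\,u(b_{j\beta})\ge\xi_j-|\beta|\quad(|\beta|<\xi_j),\qquad\kappa\,u(c_{ka})\ge\delta_k-|a|\quad(|a|<\delta_k).\tag{5}$$
By Lemma 2.2(4) it suffices to prove them for $\kappa=1$. Raising the weights of $u$ preserves flatness. So by continuity we may assume that all these weights are positive. Let $\kappa\ge1$ be the smallest number satisfying (5), and suppose $\kappa>1$.

By Lemma 2.2(2), the graded ring of $(x',\kappa u)$ is $B\otimes\operatorname{gr}\Lambda$. In it, the class of $x_j$ is $X_j+h_j$, and the relation $F_k(x)=0$ becomes
$$f_k(X+h)+g_k(X+h)=0.$$
Here $h$ and $g$ collect the terms for which (5) is an equality. Thus $(g,h)\ne0$ and $g\in\Sigma\otimes\operatorname{gr}\Lambda$, and all coefficients of $g$ and $h$ have positive degree in $\operatorname{gr}\Lambda$. The component of $(g,h)$ of lowest degree in $\operatorname{gr}\Lambda$ is therefore killed by (4). This contradicts injectivity. $\square$

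**Lemma 5.4.** *Suppose $R=\widehat{\mathcal O}_{Y,z}$ is a family over $\Lambda=\mathbb C[[w_1,\dots,w_d]]$ in normal form, with all $\xi_j\ge1$. Suppose $(x,w;\xi,1)$ is flat and defines $v_z$. Then $d(z)\le d$. Equality holds if and only if there is a $\mathcal C$-admissible weighting with weights $<1$. In that case $B_z=B$, and the admissible weightings at $z$ have exactly the filtrations and weights $t$ of the weightings $(x,u)$, where $u$ is $\mathcal C$-admissible with weights $<1$.*

*Proof.* The algebra $G_z$ is free over $\mathbb C[w]$, with $G_z/(w)=B$. A negative derivation $D$ sends each $w_i$ to a constant. Suppose $Dw=0$ and $D\neq0$. Let $e$ be maximal with $D(G_z)\subset(w)^e$. Then $D$ induces a nonzero derivation $B\to(w)^e/(w)^{e+1}$. Its components are negative derivations of $B$, contradicting rigidity.

So $D\mapsto Dw$ is injective and $d(z)\le d$. In case of equality, $G_z=B_z[w]$ and $B_z\to B$ is an isomorphism.

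Assume equality, and let $(x',w';\xi',t)$ be admissible. Write $w$ as a system of power series in $x',w'$. Its linear part in $w'$ is invertible. Hence there are regular parameters $w''$ of $\Lambda$ which, as series in $x',w'$, are congruent to $w'$ modulo $(x')$. Since $\xi'_j\ge1$, replacing $w'$ by $w''$ changes neither the filtration nor condition $(*)$.

Next, by Lemma 2.2(4), we can replace $x'$ by homogeneous polynomials in $x'$ whose classes in $B$ are the $X_j$. Now Lemma 5.3 shows that $u=(w'';t)$ is $\mathcal C$-admissible and that our filtration is that of $(x,u)$.

Conversely, let $u$ be $\mathcal C$-admissible with weights $<1$. Then the $(\xi,1)$-initial form of $F_k$ is $f_k$. So $G_z=B[w]$, with $B$ generated by the classes of $x$. By Lemma 4.3, $B=B_z$ and $d=d(z)$. Thus $(x,u)$ is admissible. $\square$

### 5.4. Semicontinuity

**Proposition 5.5.** *Let $y\in Y$. Fix a presentation of $B_y$, with generators of degrees $\xi_j\ge1$ and relations of degrees $\delta_k$. There is an étale neighbourhood $U$ of $y$, embedded in a smooth variety with étale coordinates $(x,w)$, and there are functions $F_k$ and weights $t$ with the following properties. Put $Z=\{x=0,\ w_i=0\text{ whenever }t_i>0\}$.*

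1. *We have $Z\subset U$. For $z\in U$ we have $\operatorname{inv}(z)\ge\operatorname{inv}(y)$, with equality exactly on $Z$.*
2. *At $z\in Z$, the pair $(x,F)$ is in normal form, and $(w-w(z);t)$ is optimal for $\mathcal C$. The weighting $(x,w-w(z);\xi,t)$ is admissible and realizes $t(z)$. Every admissible weighting realizing $t(z)$ has the same filtration.*
3. *If $\theta(z)=\theta(y)$ and $d(z)=d(y)$, then $B_z$ has a presentation with the same degrees $\xi,\delta$.*

*Proof. Step 1: a normal form.* Choose $x,w$ as in Section 5.1, taking them to be regular functions. Étale locally they embed $Y$ into a variety étale over affine space. Choose regular equations $F_k$ there. Since $B_y$ is rigid, we can choose $\Sigma$ so that (4) is bijective.

For $h_j\in\mathbb C[X]_{<\xi_j}$ and $H_{kl}\in\mathbb C[X]_{<\delta_k-\delta_l}$, consider
$$F_k(X+h(X),w)+\sum_lH_{kl}(X)F_l(X+h(X),w).$$
Take the terms of weight $<\delta_k$ in $X$, and reduce modulo $\Sigma$. We obtain finitely many algebraic functions of $(h,H,w)$, vanishing at the origin.

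Their differential in $(h,H)$ at the origin is triangular with respect to depth. Its diagonal part is $(\sum_jh_j\partial_jf_k+\sum_lH_{kl}f_l)_k$, which is surjective modulo $\Sigma$. By the implicit function theorem, the functions vanish for some $h(w),H(w)$, defined étale locally and equal to zero at $w=0$.

After the corresponding change of coordinates and equations, $(x,F)$ is in normal form. Apply Lemma 5.3, with the old $x$ in the role of $x'$. It shows that $(x,w;\xi,1)$ satisfies (2) and still defines $v_y$. Shrinking, we may assume that the $F_k$ cut out $U$, that $w$ is a flat map on $U$, and that $\theta\ge\theta(y)$ on $U$.

The $c_{ka}$ are functions on $M=\{x=0\}$, which is étale over $\mathbb A^d$. Consider the reduced closed subscheme
$$T=\{z\in M:\operatorname{ord}_zc_{ka}\ge\delta_k-|a|\text{ for all }k,a\}.$$
It contains $y$ and lies in $U$. We claim that near $y$ it is the locus $\theta=\theta(y)$.

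*Step 2: points of $T$.* Filter the structure sheaf of $U\times_{\mathbb A^d}T$ near the diagonal section, using $x$ with weights $\xi$. Let $\mathcal B$ be the associated graded $\mathcal O_T$-algebra.

Apply Lemma 2.2(2) over $\widehat{\mathcal O}_{T,y}$, with zero weights. It shows that $\mathcal B$ is flat over $T$ at $y$, and is defined there by the forms $\sum_{|a|=\delta_k}c_{ka}X^a$. As $\mathcal B$ is graded and finitely generated, both facts hold over a neighbourhood of $y$.

By flatness, $\mathcal B_z$ is the graded ring at $z$ of the fibre of $w$. For $z\in T$ near $y$ it is a cone, by Elkik's theorem. The map (4) is a map of vector bundles on $T$, so it remains injective. Hence $(x,F)$ is in normal form at $z$.

By the definition of $T$, the weighting $(x,w-w(z);\xi,1)$ is flat. Its graded ring is free over $\mathbb C[w]$ with fibre $\mathcal B_z$. So it is a cone with the same Hilbert function as $G_y$. By Lemma 4.1 this weighting defines $v_z$, and $\theta(z)=\theta(y)$.

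*Step 3: points outside $T$.* The locus $\theta=\theta(y)$ is closed in $U$. So it suffices to show that any smooth connected curve $\gamma:S\to U$ in this locus, passing through $y$, maps into $T$. Let $s$ be a parameter at a point over $y$, and consider the filtration $\mathfrak b$ of $R[[s]]$ given by Theorem 2.5.

By Lemma 4.3 and flatness, $\mathfrak b_1$ is the ideal of the graph. So it contains $w'_i=w_i-w_i(\gamma(s))$. Choose $x'_j\in\mathfrak b_{\xi_j}$ congruent to $x_j$ modulo $s$. By flatness and Nakayama's lemma, $\mathfrak b$ is the filtration of the weighting $(x',w',s;\xi,1,0)$. Its graded ring modulo $(s,w')$ is $B_y$, so this weighting is flat.

Now apply Lemma 5.3 over $\mathbb C[[w,s]]$. It gives $x_j\in\mathfrak b_1$ and $c_{ka}\in(w')^{\lceil\delta_k-|a|\rceil}$ for $|a|<\delta_k$. This says precisely that $\gamma$ maps into $T$.

*Step 4: conclusion.* Apply Lemma 5.2 to $(M,\mathcal C)$ and use the resulting coordinates as $w$. This is possible after an étale localization and does not change the rings $\Lambda$. Lemma 5.4 at $y$ gives $t_1<1$, so $Z\subset T$.

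Outside $T$ we have $\theta>\theta(y)$. At $z\in T$, Lemma 5.4 applies by Step 2. Either $d(z)<d(y)$, or $B_z=\mathcal B_z$ and $t(z)$ is given by the optimal weighting for $\mathcal C$. In particular $t(y)$ exists, for every point $y$. All three claims now follow from Lemma 5.2(1). $\square$

**Corollary 5.6.** *The invariant is preserved by smooth morphisms. In particular it is defined on stacks.*

*Proof.* It depends only on the complete local ring. For the projection $Y\times\mathbb A^1\to Y$, combine Lemmas 4.1, 4.2, 5.4 and 5.2(3). $\square$

**Example 5.7.** Let $Y=\{x_1x_2+x_3^2+h(w)=0\}$ with $\operatorname{ord}_0h\ge5$. Then $B_0=\mathbb C[X]/(X_1X_2+X_3^2)$, with $\xi=(2,2,2)$, and $\mathcal C=\{(h,4)\}$. Near the origin, the locus $\theta=\theta(0)$ is $\{x=0,\ \operatorname{ord}h\ge4\}$, which can be singular. For $h=w^e$ in one variable, $\theta(0)$ does not depend on $e$, while $t_1=4/e$.

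## 6. Resolution by Kollár blowups

Let $Y$ be a singular irreducible stack with Gorenstein rational singularities. By Proposition 5.5 and quasi-compactness, the invariant attains its minimum on a smooth closed substack $Z$. By Theorem 2.4(2), $Z$ lies in the singular locus.

In each chart of Proposition 5.5 centred on $Z$, the weighting $(x,w;\xi,t)$ defines ideals $\mathcal F^\lambda$ cosupported on $Z$. Their completions do not depend on the chart, so they glue.

Cover $Z$ by finitely many charts. Let $\Pi$ be the set of all positive weights of coordinates in them. Take a common rounding $\phi$, with the elements of $\Pi$ among the prescribed numbers, and put
$$\mathfrak a_\ell=\sum\mathcal F^{\lambda_1}\cdots\mathcal F^{\lambda_e},\qquad\text{summed over }\lambda_i\in\Pi\text{ with }\textstyle\sum\phi(\lambda_i)\ge\ell.$$
In every chart this is the filtration of $(x,w;\phi(\xi),\phi(t))$.

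By Lemma 2.2(3), its graded algebra, completed at $z\in Z$, is free over $\widehat{\mathcal O}_{Z,z}[w_i:t_i>0]$ with closed fibre $B_z$. So it is flat over $Z$, and its fibres are cones by Elkik's theorem. Thus $\mathfrak a$ is a Kollár centre along each component of $Z$. Let $Y'\to Y$ be the result of blowing up all components.

The proof of the next lemma uses the deformation to the normal cone, as in [W].

**Lemma 6.1.** *The invariant at every point $y'\in Y'$ is strictly greater than the minimal invariant on $Y$. If its first two entries are those of this minimum, then $B_{y'}$ has a presentation with the degrees $\xi,\delta$ of one of the chosen charts, or $y'$ does not lie over $Z$.*

*Proof.* Only points over $Z$ need attention. Let $z\in Z$, and centre the coordinates of a chart at $z$. Consider the point $o=(z,0)\in V\subset\mathcal Y$. Put $X_j=x_js^{-\phi(\xi_j)}$ and $W_i=w_is^{-\phi(t_i)}$.

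The sequence $s,W$ is regular, and the quotient by it is $B_z$. So $(\widehat{\mathcal O}_{\mathcal Y,o},X)$ is a family over $\mathbb C[[W,s]]$, with equations
$$\widetilde F_k=s^{-\phi(\delta_k)}F_k\big(s^{\phi(\xi)}X,\ s^{\phi(t)}W\big).$$
It is in normal form, because $\Sigma$ is graded.

To pass from $F_k$ to $\widetilde F_k$, one multiplies each monomial of $(\xi,t)$-weight $>\delta_k$ by a positive power of $s$ and leaves the other monomials unchanged. Hence the weights $(\xi,1,1)$ give the graded ring $B_z[W,s]=G_z[s]$. By Lemmas 4.1 and 4.2 they define $v_o$. By Lemma 5.2(3),(4), the weighting $(W,s;t,0)$ is optimal for the coefficients of $\widetilde F$. So Lemma 5.4 gives $\operatorname{inv}(o)=\operatorname{inv}(z)$ and $B_o=B_z$.

Now apply Proposition 5.5 at $o$. Near $o$ we have $\operatorname{inv}\ge\operatorname{inv}(z)$. By the uniqueness of the filtration, the locus of equality is $V$. The closure of every $\mathbb G_m$-orbit in $C\setminus V$ contains such a point $o$, so the invariant is strictly greater on $C\setminus V$. The claim about presentations follows in the same way from Proposition 5.5(3).

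Finally, $\mathcal Y\setminus V\to Y'$ is smooth, and smooth morphisms preserve both the invariant and the rigid factor. $\square$

*Proof of Proposition 3.4.* Repeat the construction as long as the stack is singular. Suppose this never stops. The minimal invariants then form a strictly increasing sequence. By Theorem 2.4(2),(3), their first entry is eventually constant. So is the second, which is an integer bounded by $n$.

Consider the points with these two entries at one such stage. By Proposition 5.5(3) and quasi-compactness, their algebras $B_y$ have presentations with degrees in a fixed finite set. By Lemma 6.1 the same set can be used at all later stages. Hence the marks $\delta_k-|a|>0$ lie in a fixed finite set.

By Lemma 5.2(2), the entry $t_1$ lies in a set of the form $\{0\}\cup\{\mu/b:b\in\mathbb Z_{>0}\}$, with finitely many $\mu$. Such a set has no infinite strictly increasing sequence. So $t_1$ is eventually constant. The same argument then applies to $t_2,\dots,t_n$ in turn, a contradiction. $\square$

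## 7. Regularity

By induction, each $Y_j$ in (3) is a quotient of a variety by a torus, and its coarse space is projective over $Y$. In particular the stabilizers of $\widetilde Y$ are abelian.

Bergh [Be, Theorem 1.2] proved that an orbifold with abelian stabilizers can be modified, by blowups in smooth centres and root stacks along smooth divisors, into a root stack over its coarse space along a simple normal crossing divisor, with that coarse space smooth. The procedure is functorial, so it does nothing on the locus where the orbifold is a scheme.

Both operations are Kollár blowups, for $\mathfrak a_k=I^k$ and $\mathfrak a_k=I^{\lceil k/e\rceil}$ respectively. So we may extend (3) and assume that $\widetilde Y$ is a root stack $q:\widetilde Y\to\overline Y$. Here $\overline Y\to Y$ is a projective resolution, and roots of orders $e_i$ are taken along smooth divisors $D_i$ with normal crossings.

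We use the following form of the tilting construction of [K, Section 5].

**Lemma 7.1.** *Let $q:\mathcal S\to S$ be the coarse space of a stack. Let $\mathcal U$ be a vector bundle on $\mathcal S$ whose fibres contain all irreducible representations of the stabilizers, and put $\mathcal H=q_*\mathcal End\,\mathcal U$. Let $g:\mathcal S'\to S$ be proper, and let $\mathcal V$ be a vector bundle on $\mathcal S'$ with $g_*\mathcal End\,\mathcal V\cong\mathcal H$ as algebras and $g_*\mathcal V\cong q_*\mathcal U$ as $\mathcal H$-modules. Then there is a fully faithful $S$-linear functor $\Phi:\mathcal D^{\rm perf}(\mathcal S)\to\mathcal D^{\rm perf}(\mathcal S')$ taking $\mathcal U$ to $\mathcal V$, compatibly with $\mathcal H$, and such that $g_*\Phi\cong q_*$.*

*Proof.* Locally over $S$ the bundle $\mathcal U$ is a projective generator. So $q_*\mathcal Hom(\mathcal U,-)$ identifies sheaves on $\mathcal S$ with $\mathcal H$-modules. Put
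$$\Phi(F)=g^{-1}q_*\mathcal Hom(\mathcal U,F)\otimes_{g^{-1}\mathcal H}\mathcal V.$$
The claims are local over $S$ and can be checked on the generator $\mathcal U$, where they are the hypotheses. $\square$

The variety in the next proposition is modelled on Artin's Brauer–Severi schemes of hereditary orders [Ar].

**Proposition 7.2.** *There are a smooth variety $P$, a projective morphism $g:P\to\overline Y$, and a fully faithful functor $\Phi:\mathcal D^b(\widetilde Y)\to\mathcal D^b(P)$ with admissible image, such that $\Phi q^*\cong g^*$ and $g_*\Phi\cong q_*$.*

*Proof.* We begin with a local model. Blow up $\mathbb A^1\times\mathbb P^{e-1}$ successively along the strict transforms of a coordinate flag $0\times\mathbb P^0\subset\dots\subset0\times\mathbb P^{e-2}$. Call the result $g:Q\to\mathbb A^1$.

In toric terms, start from a maximal cone $\langle v_0,\epsilon_1,\dots,\epsilon_{e-1}\rangle$, where $v_0$ is the ray of $\mathbb A^1$. We insert the rays $v_a=v_0+\epsilon_1+\dots+\epsilon_a$ for $a=e-1,\dots,1$. The rays $v_0,\dots,v_{e-1}$ have height one and span a cone of the new fan. So the central fiber is a reduced divisor $Q_0+\dots+Q_{e-1}$, and every intersection of its components is a nonempty smooth projective toric variety.

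Let $Q_I$ be a nonempty union of components. By Mayer–Vietoris, $H^\bullet(\mathcal O_{Q_I})=\mathbb C$. Hence $g_*\mathcal O(-Q_I)$ is the ideal of the origin. Passing to the complement of $I$, we get $g_*\mathcal O(Q_I)=\mathcal O$ whenever $Q_I$ is not the whole fibre.

Now perform these blowups on $\overline Y\times\mathbb P^{e_i-1}$ over $D_i$, and let $P$ be the fibre product of the results over $\overline Y$. Since the $D_i$ have normal crossings, $P$ is smooth. The preimage of $D_i$ is $\sum_{a=0}^{e_i-1}D_{i,a}$. Summing over multi-indices with $0\le a_i<e_i$, put
$$\mathcal U=\bigoplus_a\mathcal O_{\widetilde Y}\Big(\sum_i\frac{a_i}{e_i}D_i\Big),\qquad\mathcal V=\bigoplus_a\mathcal O_P\Big(\sum_i(D_{i,1}+\dots+D_{i,a_i})\Big).$$
By the local computation and the Künneth formula, $g_*\mathcal End\,\mathcal V$ is the algebra of matrices of rational functions whose entry from $a$ to $b$ lies in $\mathcal O(-\sum_{i:\,b_i<a_i}D_i)$. This algebra is also $q_*\mathcal End\,\mathcal U$.

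The summands with $a=0$ are the structure sheaves. So Lemma 7.1 applies and gives $\Phi$ with both isomorphisms. Its right adjoint is $g_*\mathcal Hom(\mathcal V,-)$, viewed as a functor to $\mathcal H$-modules. A left adjoint then exists by relative Serre duality. $\square$

*Proof of Theorem 1.* Apply Proposition 3.3 to the tower of Proposition 3.4, extended as above. The category $\widetilde{\mathcal D}$ is regular by Proposition 7.2. $\square$

*Proof of Theorem 2.* If $Y$ has Gorenstein rational singularities, take $\Phi(\widetilde{\mathcal D})\subset\mathcal D^b(P)$.

Conversely, let $\mathcal D\subset\mathcal D^b(P)$ be as in the theorem. Then $f_*\mathcal O_P=\mathcal O_Y$. A variety whose structure sheaf splits off the derived pushforward of the structure sheaf of a smooth variety has rational singularities [Ko], so $Y$ does.

Given $y\in Y$, choose a point of $P$ over it. Let $F\in\mathcal D$ be the component of its skyscraper sheaf in the decomposition $\langle\mathcal D^\perp,\mathcal D\rangle$. Since $f_*\mathcal D^\perp=0$, we have $f_*F=\mathcal O_y$. By crepancy, $\mathrm{Ext}^i(\mathcal O_y,\mathcal O_Y)=\mathrm{Ext}^i(F,\mathcal O_P)$, which vanishes for $i\gg0$. So $Y$ is Gorenstein. $\square$

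**Remark 7.3.** Lank [La, Corollary 1.3] proved that for klt $Y$ the pushforward $\mathcal D^b(\overline Y)\to\mathcal D^b(Y)$ is a Verdier localization. The functor $q_*$ is one too, since $q^*$ is fully faithful. Hence $\pi_*:\widetilde{\mathcal D}\to\mathcal D^b(Y)$ is a Verdier localization.

## 8. Threefolds

Let $Y$ be as in Theorem 3. By Reid [R] there is a projective crepant birational morphism $Y_0\to Y$ with $Y_0$ Gorenstein and terminal. By J. A. Chen [ChJ], a terminal threefold singularity is resolved by a sequence of divisorial contractions to points between terminal threefolds.

Thus we have a tower $Y_r\to\dots\to Y_0$ of terminal varieties with $Y_r$ smooth. Each step $f:Y_j\to Y_{j-1}$ contracts a prime divisor $E$ to a point, $-E$ is $f$-ample, and
$$K_{Y_j}=f^*K_{Y_{j-1}}+aE,\qquad a\in\mathbb Q_{>0}.$$

The divisors on $Y_j$ that are exceptional over $Y_0$ form a group $L_j\cong\mathbb Z^j$. They are $\mathbb Q$-Cartier, and $K_j=K_{Y_j/Y_0}$ belongs to $L_j$. Put
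$$\mathcal S_j=\Big[\operatorname{Spec}_{Y_j}\bigoplus_{D\in L_j}\mathcal O(D)\Big/\mathbb G_m^j\Big].$$
This stack has coarse space $Y_j$. On it every $\mathcal O(D)$ is a line bundle, and these bundles realize all characters of the stabilizers. Note that $\mathcal S_r=Y_r$.

There need not be a morphism $\mathcal S_j\to\mathcal S_{j-1}$. In its place we construct a functor, in the spirit of [Ka].

**Lemma 8.1.** *Let $D\in L_{j-1}$, and let $D'=f^*D+\epsilon E$ be an integral divisor with $-1<\epsilon<a+1$. Then $f_*\mathcal O(D')=\mathcal O(D)$.*

*Proof.* Suppose $\epsilon\le a$. Then $D'-K_{Y_j}$ is $f$-nef, so the higher direct images vanish by the Kawamata–Viehweg theorem. The zeroth is $\mathcal O(D)$, because $D'\ge\lfloor f^*D\rfloor$.

If $\epsilon>a$, apply this to $K_j-D'$ and dualize. This is allowed because $\mathbb Q$-Cartier divisorial sheaves on klt varieties are Cohen–Macaulay [KM, Corollary 5.25]. $\square$

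**Proposition 8.2.** *For each $j$ there is an exceptional collection in $\mathcal D^{\rm perf}(\mathcal S_j)$ whose objects are supported over points of $Y_0$ and have zero pushforward to $Y_0$, and whose triangulated envelope contains the cone of $\mathcal O\to\mathcal O(K_j)$.*

*Proof.* For $j=0$ take the empty collection. Let $j>0$. For $D\in L_{j-1}$, let $D^\sharp$ be the integral divisor $f^*D+\epsilon E$ with $a-1<\epsilon\le a$. Then $0^\sharp=\lfloor a\rfloor E$ and $K_{j-1}^\sharp=K_j$.

Choose a finite subset of $L_{j-1}$ that contains $0$ and $K_{j-1}$ and represents all classes modulo Cartier divisors. Summing over it, put $\mathcal U=\bigoplus\mathcal O(D)$ and $\mathcal V=\bigoplus\mathcal O(D^\sharp)$. By Lemma 8.1,
$$f_*\mathcal O(D_2^\sharp-D_1^\sharp)=\mathcal O(D_2-D_1),\qquad f_*\mathcal O(D^\sharp)=\mathcal O(D).$$
So Lemma 7.1 gives a fully faithful functor $\Phi:\mathcal D^{\rm perf}(\mathcal S_{j-1})\to\mathcal D^{\rm perf}(\mathcal S_j)$ commuting with pushforward to $Y_0$. It takes $\mathcal O\to\mathcal O(K_{j-1})$ to $\mathcal O(\lfloor a\rfloor E)\to\mathcal O(K_j)$.

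For $1\le k\le\lfloor a\rfloor$, let $\mathcal E_k$ be the cone of $\mathcal O((k-1)E)\to\mathcal O(kE)$ on $\mathcal S_j$. By Lemma 8.1 it has zero pushforward to $Y_{j-1}$. By Kawamata–Viehweg vanishing, $f_*\mathcal O(-E)$ is the ideal of a point, so $H^\bullet(\mathcal O_E)=\mathbb C$. The computation in Proposition 3.3 now shows that $\mathcal E_{\lfloor a\rfloor},\dots,\mathcal E_1$ is an exceptional collection.

Lemma 8.1 also shows that $f_*\mathcal O(D^\sharp-kE)\to f_*\mathcal O(D^\sharp-(k-1)E)$ is an isomorphism. Hence there are no morphisms from $\mathcal E_k$ to the image of $\Phi$.

The image under $\Phi$ of the previous collection, followed by $\mathcal E_{\lfloor a\rfloor},\dots,\mathcal E_1$, therefore has the required properties. $\square$

*Proof of Theorem 3.* Take $\widetilde Y=Y_r$, so that $\omega_\pi=\mathcal O(K_r)$. Let $\mathcal A$ be generated by the collection of Proposition 8.2. Its objects have proper supports, so $\mathcal A$ is admissible. They are supported over points of $Y$, and a perfect complex is a complex of free modules near a point, so $\mathcal A$ is $Y$-linear. By Lemma 2.1, ${}^\perp\mathcal A$ is a crepant categorical resolution of $\mathcal D^b(Y)$. $\square$

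The dimension was used only to obtain the tower. In dimension at least four we do not know whether the orbifold in Theorem 1 can be replaced by a variety birational to $Y$.

## References

[A1] R. Abuaf, *Wonderful resolutions and categorical crepant resolutions of singularities*, arXiv:1209.1564.

[A2] R. Abuaf, *Categorical crepant resolutions for quotient singularities*, arXiv:1406.4409.

[ATW] D. Abramovich, M. Temkin, J. Włodarczyk, *Functorial embedded resolution via weighted blowings up*, Algebra Number Theory 18 (2024).

[Ar] M. Artin, *Left ideals in maximal orders*, Lecture Notes in Math. 917 (1982).

[Be] D. Bergh, *Functorial destackification of tame stacks with abelian stabilisers*, arXiv:1409.5713.

[Bl] H. Blum, *Existence of valuations with smallest normalized volume*, Compos. Math. 154 (2018).

[BL] H. Blum, Y. Liu, *The normalized volume of a singularity is lower semicontinuous*, J. Eur. Math. Soc. 23 (2021).

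[BFFU] S. Boucksom, T. de Fernex, C. Favre, S. Urbinati, *Valuation spaces and multiplier ideals on singular varieties*, in Recent Advances in Algebraic Geometry (2015).

[ChJ] J. A. Chen, *Explicit resolution of three dimensional terminal singularities*, Adv. Stud. Pure Math. 70 (2016).

[ChZ] Z. Chen, *Stable degeneration of families of klt singularities with constant local volume*, arXiv:2405.19273.

[E] R. Elkik, *Singularités rationnelles et déformations*, Invent. Math. 47 (1978).

[F] C. Fietz, *Categorical resolutions of cuspidal singularities*, arXiv:2411.19380.

[GMSY] J. Gauntlett, D. Martelli, J. Sparks, S.-T. Yau, *Obstructions to the existence of Sasaki–Einstein metrics*, Comm. Math. Phys. 273 (2007).

[HS] X. Hu, M. Schimpf, *Minimal categorical resolutions need not exist*, arXiv:2612.34707.

[Ka] Y. Kawamata, *Log crepant birational maps and derived categories*, J. Math. Sci. Univ. Tokyo 12 (2005).

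[KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press (1998).

[Ko] S. Kovács, *A characterization of rational singularities*, Duke Math. J. 102 (2000).

[K] A. Kuznetsov, *Lefschetz decompositions and categorical resolutions of singularities*, arXiv:math/0609240.

[KL] A. Kuznetsov, V. Lunts, *Categorical resolutions of irrational singularities*, Int. Math. Res. Not. (2015).

[KS] A. Kuznetsov, E. Shinder, *Categorical absorptions of singularities and degenerations*, arXiv:2207.06477.

[La] P. Lank, *Bondal–Orlov localization for klt type singularities*, arXiv:2612.37725.

[Li] C. Li, *Minimizing normalized volumes of valuations*, Math. Z. 289 (2018).

[LX] C. Li, C. Xu, *Stability of valuations: higher rational rank*, Peking Math. J. 1 (2018).

[LiuX] Y. Liu, C. Xu, *K-stability of cubic threefolds*, arXiv:1706.01933.

[M] M. McQuillan, *Very functorial, very fast, and very easy resolution of singularities*, Geom. Funct. Anal. 30 (2020).

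[N] F. Nironi, *Grothendieck duality for Deligne–Mumford stacks*, arXiv:0811.1955.

[R] M. Reid, *Minimal models of canonical 3-folds*, Adv. Stud. Pure Math. 1 (1983).

[W] J. Włodarczyk, *Functorial resolution by torus actions*, preprint (2022).

[X] C. Xu, *A minimizing valuation is quasi-monomial*, arXiv:1907.01114.

[XZ1] C. Xu, Z. Zhuang, *Uniqueness of the minimizer of the normalized volume function*, Camb. J. Math. 9 (2021).

[XZ2] C. Xu, Z. Zhuang, *Stable degenerations of singularities*, J. Amer. Math. Soc. 38 (2025).

[XZ3] C. Xu, Z. Zhuang, *Boundedness of log Fano cone singularities and discreteness of local volumes*, arXiv:2404.17134.
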